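\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[hidelinks]{hyperref}

\newcommand{\A}{\mathbb{A}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\WF}{\mathrm{WF}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}

\numberwithin{equation}{section}
\newtheorem{Thm}[equation]{Theorem}
\newtheorem{Prop}[equation]{Proposition}
\newtheorem{Lem}[equation]{Lemma}
\newtheorem{Cor}[equation]{Corollary}

\title[Prescribed rational leading orbits]{Automorphic representations of classical groups\\ with a prescribed rational leading orbit}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 11F27 and 11F30; Secondary 11F70, 22E50}

\begin{document}

\begin{abstract}
We determine the rational nilpotent orbits which occur as leading orbits of automorphic representations of symplectic, metaplectic, orthogonal, unitary and quaternionic unitary groups, of any Witt index, over a number field. For each rational orbit of good parity we construct a representation with no other leading rational orbit, and we prove that it is square integrable under an explicit condition on the orbit.
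\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

In this paper we construct automorphic forms whose largest Fourier coefficient is attached to a given rational nilpotent orbit. We work with the isometry group $G=G(V)$ of an arbitrary $\epsilon$-Hermitian space $V$ over $D$. Here $D$ is a number field $F$, a quadratic extension of $F$, or a quaternion division algebra over $F$. For symplectic $V$ we also consider genuine forms on the metaplectic cover.

Each nilpotent $G(F)$-orbit in $\g(F)$ defines a Fourier coefficient. The orbits whose coefficients do not vanish on an automorphic representation $\Pi$ form its wave-front set $\WF(\Pi)$. Those with maximal partition are the \emph{leading orbits} of $\Pi$. Leading orbits are always special. This was proved over $p$-adic fields by M{\oe}glin \cite{Mo96}, and over number fields by Jiang, Liu and Savin \cite{JLS}, following \cite{GRS} and \cite{Gi}; see also \cite{GGS2}. We are concerned with the converse, in its rational form. A rational orbit consists of a partition together with a sequence of Hermitian spaces $M_1,M_2,\dotsc$, where $M_k$ records the Jordan blocks of length $k$. One partition usually carries infinitely many rational orbits. We ask which of them are leading orbits, and whether one of them can be separated from all the others.

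For orbits with $X^2=0$, these questions belong to the theory of singular and distinguished automorphic forms of Howe \cite{Ho81} and Li \cite{Li89,Li97}. For larger orbits, Jiang and Liu have treated families of residual representations \cite{JL16} and proved upper bounds in terms of Arthur parameters \cite{JL21}. Coefficients of degenerate Eisenstein series on symplectic groups are studied in \cite{HL}. The transfer of Fourier coefficients under theta lifting is due to M{\oe}glin \cite{Mo98} and Gomez--Zhu \cite{GZ,Zhu} in the local case, and to Wang \cite{Wa} for lifts of cusp forms.

To state our results, consider the column lengths of the partition of $\cO$. We say that $\cO$ has \emph{good parity} if they are all odd (for metaplectic and odd orthogonal groups) or all even (for symplectic and even orthogonal groups). For unitary and quaternionic groups every orbit has good parity. An orbit of good parity is \emph{reduced} if, for each $k$ not exceeding the largest part, $M_k$ is either of symplectic type, or else is neither zero nor a split binary quadratic space. Our first result separates rational orbits.

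\begin{Thm}
\label{thm:A}
Let $\cO$ be a rational nilpotent orbit of good parity.
\begin{enumerate}[(i)]
\item There is an automorphic representation $\Pi_\cO$, possibly reducible, whose only leading rational orbit is $\cO$.
\item If $\cO$ is reduced, then $\Pi_\cO$ is square integrable. Hence $\cO$ is the only leading rational orbit of an irreducible representation in the discrete spectrum.
\end{enumerate}
\end{Thm}

From this we obtain the complete list of leading orbits. The definition of a special orbit is recalled in \S\ref{subs:orbits}.

\begin{Thm}
\label{thm:B}
For a rational nilpotent orbit $\cO$, the following are equivalent:
\begin{enumerate}[(i)]
\item $\cO$ is special;
\item $\cO$ is a leading orbit of an automorphic representation;
\item there is an irreducible unitarizable automorphic representation $\pi$ such that $\cO\in\WF(\pi)$ and the partition of $\cO$ dominates that of every orbit in $\WF(\pi)$.
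\end{enumerate}
In particular, (iii) holds for every rational nilpotent orbit of a unitary or quaternionic unitary group.
\end{Thm}

We build $\Pi_\cO$ by theta lifting, adding one column at a time. Such iterated lifts have been used by M{\oe}glin \cite{Mo94} and, over the reals, by Barbasch, Ma, Sun and Zhu \cite{BMSZ}. In our situation the intermediate forms are usually not cuspidal, and the theta integrals diverge. Following Kudla--Rallis \cite{KR} and Ichino \cite{Ic}, we force convergence by a condition at one place. The main observation is that this condition has no effect on the Fourier coefficient attached to $\cO$.

The paper is organized as follows. Sections \ref{sec:prelim} and \ref{sec:theta} fix the notation, state the results we quote, and set up the regularization. In Section \ref{sec:coeff} we compute the coefficient of the lift of an arbitrary automorphic form. Section \ref{sec:lifts} defines $\Pi_\cO$ and proves Theorem \ref{thm:A}(i). Part (ii) is proved in Section \ref{sec:L2}, where Kudla's filtration controls the exponents. Section \ref{sec:Eis} deduces Theorem \ref{thm:B}, and Section \ref{sec:local} gives its $p$-adic counterpart.

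\section{Preliminaries}
\label{sec:prelim}

\subsection{Groups}
Let $\A$ be the ring of adeles of $F$, and fix a non-trivial character $\psi$ of $F\backslash\A$. We write $[H]=H(F)\backslash H(\A)$; this has volume $1$ when $H$ is unipotent.

The space $V$ is a right $D$-module with a non-degenerate $\epsilon$-Hermitian form $(\cdot,\cdot)$, linear in the second variable. We say that $V$ is of \emph{symplectic}, \emph{orthogonal} or \emph{unitary type} according as $G$ is a form of $\Sp$, $\mathrm O$ or $\GL$. The type depends only on $(D,\epsilon)$, and we set $\eta(V)=1,-1,0$ in the three cases. The \emph{size} $d(Y)$ of a $D$-space $Y$ is $\dim_DY$, doubled if $D$ is a quaternion algebra. The rank of a linear map is the size of its image. By $\tr$ we mean the trace over $F$.

When $D=F$ and $V$ is symplectic, we distinguish the linear case from the metaplectic case. In the latter, $G(\A)$ and $G(F_v)$ stand for the double covers, and all forms and representations are genuine. Rational points and unipotent subgroups are lifted canonically. An \emph{automorphic representation} is any $(\g_\infty,K_\infty)\times G(\A_f)$-stable space of automorphic forms. If $f$ is an automorphic form and $v$ is finite, the $G(F_v)$-module $\langle f\rangle_v$ generated by $f$ has finite length.

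We call a finite place $v$ \emph{simple} if $D\otimes F_v$ is a simple algebra. This excludes only the places which split in a quadratic $D$. At a simple place we use Morita equivalence, without further mention, to regard $V_v$ as a space over a division algebra. Types and sizes are unchanged.

\subsection{Nilpotent orbits}
\label{subs:orbits}
For a nilpotent $X\in\g(F)$ choose an $\mathfrak{sl}_2$-triple with semisimple element $H$ and $[H,X]=-2X$. Let $V_j$ and $\g_j$ be the eigenspaces of $H$. We use the notation $V_{\geq j}$, $V_{[i,j]}$ for their sums. We have
\[
V=\bigoplus_{k\geq1}M_k\otimes S_k,
\]
where $S_k$ is the irreducible $\mathfrak{sl}_2$-module of dimension $k$. We identify $M_k$ with the corresponding space of highest weight vectors and give it the form $(u,X^{k-1}v)$. The orbit $\cO$ of $X$ is determined by the isometry classes of the $M_k$ (see \cite[\S3]{GZ}). The columns of its partition are
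\[
c_k=\rk X^{k-1}-\rk X^k,\qquad\text{so that}\quad d(M_k)=c_k-c_{k+1}.
\]
For a nilpotent $X_1$ over any extension of $F$, we write $X_1\leq X$ if $\rk X_1^k\leq\rk X^k$ for all $k$. This is the dominance order on partitions.

In unitary type, every positive integer is called \emph{good}. In the metaplectic case and for odd-dimensional quadratic spaces, the good integers are the odd ones. In the remaining cases they are the even ones. Thus $\cO$ has good parity if all its non-zero columns are good. It is \emph{special} if each positive integer which is not good occurs an even number of times among the columns. This is the usual notion \cite[\S6.3]{CM}; in the metaplectic case it is the notion of a metaplectic-special orbit of \cite{JLS}, expressed in terms of columns.

\subsection{Descent}
\label{subs:descent}
Put $V'=V/\ker X$ and let $w\colon V\to V'$ be the projection. The formula $(wu,wv)'=(u,Xv)$ makes $V'$ a non-degenerate $(-\epsilon)$-Hermitian space. Denote by $y^*$ the adjoint of $y\in\Hom_D(V,V')$, so that $(yu,v')'=(u,y^*v')$. Then
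\[
w^*w=X,\qquad X':=ww^*\in\g'(F),
\]
and $X'$ is the map induced by $X$. Its orbit $\cO'$ under $G'=G(V')$ is the \emph{descent} of $\cO$. It has $M_k'=M_{k+1}$ and columns $c_2,c_3,\dotsc$, and we may take $V_j'=w(V_{j+1})$. We write $w_j$ for the restriction of $w$ to $V_j$. It is a bijection onto $V'_{j-1}$ when $j\geq1$.

When $V$ is an odd-dimensional quadratic space, we place $G'$ in the metaplectic case. With this convention, descent preserves good parity and the property of being reduced.

Let $V''=V/\ker X^2$ be the second descent. The subspace $R=XV\cap\ker X$ is isotropic, and $R^\perp=\ker X+XV$. Since $(Xu,Xv)=-(u,X^2v)$, we get $R^\perp/R\cong M_1\oplus(-V'')$. Therefore
\begin{equation}
\label{eq:witt}
V\oplus V''\ \text{ is Witt equivalent to }\ M_1.
\end{equation}

\subsection{Fourier coefficients}
Set $\kappa(X,Z)=\frac12\tr(XZ)$, $U=\exp\g_{\geq2}$ and $\psi_X(\exp Z)=\psi(\kappa(X,Z))$. The Fourier coefficient attached to $X$ is
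\[
\cF_X(f)(g)=\int_{[U]}f(ug)\psi_X(u)^{-1}\,du,
\]
and $\cO\in\WF(\Pi)$ means that $\cF_X$ is non-zero on $\Pi$.

Let $v$ be a finite place. A nilpotent $X_1\in\g(F_v)$ \emph{occurs} in a smooth representation of $G(F_v)$ if the corresponding twisted Jacquet module is non-zero. The representation is \emph{bounded by $\cO$} if every $X_1$ which occurs in it satisfies $X_1\leq X$. By exactness, this property passes to sums and subquotients. If an automorphic representation is bounded by $\cO$ at one finite place, then every element of its wave-front set is $\leq X$.

We use the following three results.

\begin{Thm}
\label{thm:known}
\begin{enumerate}[(i)]
\item Leading orbits are special, for automorphic representations and for smooth representations over $p$-adic fields.
\item Let $S\in\g(F)$ be diagonalizable with integer eigenvalues and $[S,X]=-2X$. Let $N_S$ be the unipotent group with Lie algebra $\g^S_{\geq2}\oplus(\g^S_1\cap\g^X)$, where $\g^X$ is the centralizer of $X$. If the $(N_S,\psi_X)$-coefficient is non-zero on $\Pi$, then $\cO\in\WF(\Pi)$.
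\item Let $P=LN$ be a parabolic subgroup over $F_v$, and $\sigma$ a representation of $L(F_v)$ of finite length. Every element which occurs in $\mathrm{Ind}_P^G\sigma$ is a limit of conjugates of elements $X_L+X_N$, with $X_L$ occurring in $\sigma$ and $X_N\in\mathrm{Lie}\,N$.
\end{enumerate}
\end{Thm}

Part (i) is \cite[Theorems 11.1 and 11.2]{JLS}; it is vacuous for $D\neq F$. Part (ii) is \cite[Theorem C]{GGS1}; see also \cite[\S8]{GGS2}. Part (iii) is \cite[I.16 and II.1.3]{MW87}, with \cite{Va} for residue characteristic $2$; for covers see \cite{Pa} and \cite[\S6]{GWZ}. For disconnected $G$ one applies (ii) and (iii) to the identity component.

\section{Theta correspondence}
\label{sec:theta}

\subsection{The Weil representation}
In this section $V'$ is any $(-\epsilon)$-Hermitian space. Give $W=\Hom_D(V,V')$ the symplectic form $\langle y,z\rangle=\tr(y^*z)$, and let $(g,h)\in G\times G'$ act by $y\mapsto hyg^{-1}$. For $Z\in\g$ and $Z'\in\g'$ we have
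\begin{equation}
\label{eq:moment}
\tfrac12\langle Z\cdot y,y\rangle=\kappa(y^*y,Z),\qquad
\tfrac12\langle Z'\cdot y,y\rangle=-\kappa(yy^*,Z').
\end{equation}
The map $y\mapsto y^*$ is an isometry onto $\Hom_D(V',V)$, so the construction is symmetric in $V$ and $V'$.

Let $\omega=\omega_{V,V'}$ be the Weil representation of $G(\A)\times G'(\A)$, defined using the splittings of \cite{Ku94} and unitary splitting characters. A symplectic group is replaced by its cover exactly when the other space is quadratic of odd dimension. The Heisenberg group acts by operators $\lambda(y)$, $y\in W(\A)$, with
\[
\lambda(y)\lambda(z)=\psi(\tfrac12\langle y,z\rangle)\lambda(y+z),\qquad
\omega(g)\lambda(y)\omega(g)^{-1}=\lambda(gy).
\]
Let $\theta$ be the theta functional, and put $\theta_\phi(g,h)=\theta(\omega(g,h)\phi)$. For an isotropic $F$-subspace $I\subset W$ define
\[
\theta_I(\phi)=\int_{[I]}\theta(\lambda(z)\phi)\,dz,\qquad
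\theta_{I,y}=\theta_I\circ\lambda(y).
\]
In the mixed model attached to $I$, the functional $\theta_{I,y}$ is evaluation at $y$ followed by the theta functional of $I^\perp/I$. The functional $\theta_I$ is non-zero and is invariant under $\lambda(I(\A))$ and $\lambda(I^\perp(F))$. For rational $y$, for $\gamma\in\Sp(W)(F)$ and for isotropic $J\supset I$, we have
\begin{equation}
\label{eq:expand}
\theta_{I,y}\circ\omega(\gamma)=\theta_{\gamma^{-1}I,\gamma^{-1}y},\qquad
\theta_{I,y}=\sum_{y'\in(y+I^\perp(F))/J^\perp(F)}\theta_{J,y'}.
\end{equation}
The second formula is an absolutely convergent Fourier expansion. If $n$ is an adelic point of a unipotent $F$-group which preserves $I$ and acts trivially on $I^\perp/I$, then $\theta_I\circ\omega(n)=\theta_I$. Hence
\begin{equation}
\label{eq:unip}
\theta_{I,y}(\omega(n)\phi)=\theta_{I,n^{-1}y}(\phi)
=\psi(-\tfrac12\langle z,y\rangle)\,\theta_I(\lambda(z)\lambda(y)\phi),
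\end{equation}
where $z=n^{-1}y-y$. In particular, $n$ acts on $\theta_{I,y}$ by a scalar if $z\in I(\A)$. The same formula holds locally for evaluation at $y$.

For $e,e'\in V$ define $Z_{e,e'}\in\g$ by $Z_{e,e'}u=e(e',u)-\epsilon\,e'(e,u)$. Then
\begin{equation}
\label{eq:Zee}
\kappa(X,Z_{e,e'})=\tr_{D/F}(e',Xe)\qquad(X\in\g).
\end{equation}

\begin{Lem}
\label{lem:embed}
Let $X\in\g(F)$ be nilpotent. If $\cF_X(\theta_\phi(\cdot,1))\neq0$ for some $\phi$, then $V/\ker X$ embeds isometrically in $V'$. The analogous statement holds at a simple place $v$ if $X$ occurs in $\omega_v$.
\end{Lem}

\begin{proof}
Take $I=\Hom(V/V_{\geq0},V')$. Then $W/I^\perp=\Hom(V_{\geq1},V')$, and we extend each element $x$ of this space by zero on $V_{\leq0}$. The group $U_x=\{u\in U:ux\in x+I\}$ is normal in the stabilizer of $x+I^\perp$ in $U$. By \eqref{eq:unip} it acts on the fibre at $x$ by a character. The $U$-orbit of $x$ contributes nothing to the coefficient unless this character is $\psi_X$. Thus the two characters agree for some rational $x$. Locally the same conclusion follows from \cite[Theorem 6.9]{BZ}.

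Using $Z_{e,e'}$ with $e,e'\in V_{\geq1}$, we see from \eqref{eq:moment} and \eqref{eq:Zee} that $(xe',xe)'=(e',Xe)$ on $V_{\geq1}$. This form has radical $V_{\geq2}$. Suppose that $0\neq e\in\ker x$, and let $e_j$ be its component of lowest weight. Then $j\geq2$ and $Xe_j\neq0$. For $e'\in V_{2-j}$ the element $\exp Z_{e,e'}$ lies in $U$ and fixes $x$, so it acts trivially on the fibre. By \eqref{eq:Zee}, $\psi_X$ is non-trivial on these elements. This contradiction shows that $x$ is injective.

Consequently $V'$ contains the orthogonal sum of $x(V_1)$ and a hyperbolic space with maximal isotropic subspace $x(V_{\geq2})$. That sum is isometric to $V/\ker X$.
\end{proof}

\subsection{Local lifts}
\label{subs:local}
Let $v$ be a simple place. For a representation $\sigma$ of $G'(F_v)$ of finite length, set $\Theta(\sigma)=(\omega_v\otimes\sigma)_{G'(F_v)}$. If $\sigma$ is irreducible, this is the full theta lift of $\sigma^\vee$. The following is due to Gomez and Zhu \cite[Theorem 3.7 and Proposition 3.8]{Zhu}.

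\begin{Thm}
\label{thm:GZ}
If $X_1$ occurs in $\Theta(\sigma)$, then $X_1=y^*y$ for some $y\in W(F_v)$ such that one of $\pm yy^*$ occurs in $\sigma$.
\end{Thm}

Next let $v$ be an odd simple place at which $D$, $V$ and $V'$ are unramified. We call an irreducible representation \emph{principal} if its cuspidal support lies on a minimal Levi subgroup $\GL_1^n\times G(V_{\mathrm{an}})$. The irreducible subquotients of a module generated by a spherical vector are principal, and so are those of its Jacquet modules. The \emph{exponents} of a principal representation are the real numbers $e$ with $|\chi|=|\cdot|^e$, where $\chi$ runs over the characters of $\GL_1$ in the cuspidal support. For a classical group they are defined up to sign. For a principal representation $\tau$ of $\GL_k$ they form a well-defined multiset $E(\tau)$. We write $R_k$ for the normalized Jacquet functor to $\GL_k\times G(V^{(k)})$, where $V^{(k)}$ is $V_v$ with $k$ hyperbolic planes removed.

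Put
\[
b(V,V')=d(V)-d(V')+\eta(V)=-b(V',V),
\]
and let $b_0\in\{-1,0,1\}$ be the same number for the anisotropic kernels at $v$. Let $\xi_{V'}$ be the unitary character of $\GL_1\subset G$ which appears in the mixed model of $\omega_v$. If $V$ is symplectic, $\xi_{V'}$ may be genuine. In that type it depends only on the Witt class of $V'_v$ and is multiplicative in $V'_v$; for even-dimensional $V'_v$ it is the discriminant character.

We need Kudla's theorems on cuspidal supports and on the Jacquet modules of $\omega_v$ (\cite[Theorems 2.5 and 2.8]{Ku86}, \cite[Chapter 3, IV]{MVW}) in the following form.

\begin{Thm}
\label{thm:Kudla}
Let $\sigma$ be principal, let $\pi$ be a principal subquotient of $\Theta(\sigma)$, and put $b=b(V,V')$.
\begin{enumerate}[(i)]
\item If $b\geq b_0$, the characters in the cuspidal support of $\pi$ are unitary twists of those of $\sigma$, together with $\xi_{V'}|\cdot|^t$ for $t=\frac{b-1}2,\frac{b-3}2,\dotsc,\frac{b_0+1}2$.
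\item If $b<b_0$, the cuspidal support of $\sigma^\vee$ contains $\xi_V|\cdot|^{(-b-1)/2}$.
\item Let $\tau\otimes\rho$ be an irreducible subquotient of $R_k(\pi)$. Then there are a decomposition $k=j+a$ and an irreducible subquotient $\tau'\otimes\rho'$ of $R_a(\sigma)$ such that
\[
E(\tau)=\{\tfrac{1-b}2,\tfrac{3-b}2,\dotsc,\tfrac{2j-1-b}2\}\cup E(\tau')
\]
and $\rho$ is a subquotient of $\Theta(\rho')$ for the pair $(V^{(k)},V'^{(a)})$. For this pair, $b$ is replaced by $b-2j$.
\end{enumerate}
\end{Thm}

Parts (i) and (ii) are usually stated for irreducible quotients. They hold for subquotients because $\Theta(\sigma)$ has finite length and so decomposes according to cuspidal support. For (iii), take the $a$-th quotient of Kudla's filtration of $R_k(\omega_v)$, tensor with $\sigma$ and take $G'$-coinvariants. Up to unitary twists, the result is induced from
\[
|{\det}_{\GL_j}|^{(j-b)/2}\otimes\bigl(\omega_{V^{(k)},V'^{(a)}}\otimes R_a(\sigma)\bigr)_{G(V'^{(a)})}.
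\]

\subsection{Regularization}
Fix once and for all a simple place $v_0$. If $V'$ is anisotropic over $F$, we call every $\phi\in\omega$ regular. Otherwise fix an isotropic line $e_1D\subset V'$ and put $V^\dagger=e_1^\perp/e_1D$. Evaluation at $0$ in the mixed model attached to $\Hom(V,e_1D)$ is a map
\[
\mathrm{ev}\colon\omega_{V,V',v_0}\to\omega_{V,V^\dagger,v_0},
\]
which is $G(F_{v_0})$-equivariant up to a character. Let $\omega_{v_0}^{\mathrm{reg}}$ consist of the vectors all of whose $G'(F_{v_0})$-translates lie in $\ker(\mathrm{ev})$. We call $\phi$ \emph{regular} if it lies in $\omega^{\mathrm{reg}}_{v_0}\otimes\omega^{v_0}$. The regular vectors form a $G(\A)\times G'(\A)$-submodule.

\begin{Lem}
\label{lem:reg}
\begin{enumerate}[(i)]
\item If $\phi$ is regular, then $\theta_\phi(g,h)$ is rapidly decreasing in $h\in[G']$, with bounds of moderate growth in $g$.
\item Let $X\in\g(F)$ be nilpotent with $\rk X=d(V')$. Then $\omega^{\mathrm{reg}}_{v_0}$ maps onto the twisted Jacquet module $(\omega_{v_0})_{U,\psi_X}$.
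\end{enumerate}
\end{Lem}

\begin{proof}
We may assume that $V'$ is isotropic. Part (i) is the argument of \cite{KR,Ic}. Extend $e_1$ to a basis $e_1,\dotsc,e_m$ of a maximal isotropic subspace. Let $a(t)$ multiply $e_i$ by $t_i>0$ at the infinite places. By reduction theory, $[G']$ is covered by the elements $a(t)c$, where $c$ lies in a compact set and $t_1/t_2,\dotsc,t_{m-1}/t_m,t_m$ are bounded below. (For a split even orthogonal group, the bound on $t_m$ is arranged by a rational reflection.)

In the mixed model, $\theta_\phi(g,a(t)c)$ is a character of $t$ times a sum over rational $x_1,\dotsc,x_m$. Its terms are the values of $\omega(g,c)\phi$ at $(t_1x_1,\dotsc,t_mx_m)$, paired with a fixed theta functional. The terms with $x_1=0$ vanish by regularity. The sum of the others decreases faster than any power of $t_1$, and every $t_i$ is $O(t_1)$.

For (ii), send $\phi$ to the function $h\mapsto\mathrm{ev}(\omega(h)\phi)$. This function is determined by its restriction to a special maximal compact subgroup, where it takes finitely many values. Thus, as a $U(F_{v_0})$-module, $\omega_{v_0}/\omega_{v_0}^{\mathrm{reg}}$ embeds in a direct sum of copies of $\omega_{V,V^\dagger,v_0}$. Since $d(V^\dagger)<\rk X$, Lemma \ref{lem:embed} shows that its twisted Jacquet module is zero.
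\end{proof}

For an automorphic form $f$ on $G'(\A)$ and a regular $K_\infty$-finite $\phi$, we can now define
\[
\theta(\phi,f)(g)=\int_{[G']}\theta_\phi(g,h)f(h)\,dh.
\]
This is an automorphic form. Indeed, each $G$-invariant element of the enveloping algebra acts on $\omega$ as a $G'$-invariant element does \cite{Ho89}, so finiteness under the centre is inherited from $f$.

\section{Fourier coefficients of the lifts}
\label{sec:coeff}

In this section $X\neq0$ is any nilpotent element of $\g(F)$, and $V',w,X'$ are as in \S\ref{subs:descent}. We prove the following.

\begin{Thm}
\label{thm:coeff}
Let $f$ be any automorphic form on $G'(\A)$. Then $\cF_{X'}(f)\neq0$ if and only if $\cF_X(\theta(\phi,f))\neq0$ for some regular $K_\infty$-finite $\phi$.
\end{Thm}

Put $W_{a,b}=\Hom(V_{-a},V'_b)$ and grade $W$ by $a+b$, so that $w$ has degree $-1$. Let
\[
I=W_{\geq1},\qquad \ell=\theta_{I,w},\qquad N'=\exp\g'_{\geq1},\qquad U'=\exp\g'_{\geq2}.
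\]
By \eqref{eq:unip} and \eqref{eq:moment}, $\ell$ is invariant under $N'(F)$ and
\begin{equation}
\label{eq:ell}
\ell\circ\omega(u)=\psi_{X'}(u)^{-1}\ell\qquad(u\in U'(\A)).
\end{equation}

Let $r$ be the largest weight of $V$. For $0\leq k\leq r$, let $H_k\subset G'$ be the subgroup which preserves $V'_{\geq j}$ and acts trivially on $V'_{\geq j}/V'_{\geq j+1}$ for all $j\geq k$. These groups are unimodular, with $H_0=N'$ and $H_r=G'$. For any $\phi\in\omega$ and any continuous $f$ of moderate growth on $[G']$, put
\[
B_k(\phi,f)=\int_{N'(F)\backslash H_k(\A)}\ell(\omega(h)\phi)f(h)\,dh.
\]

\begin{Lem}
\label{lem:conv}
The integral $B_k(\phi,f)$ converges absolutely. It is continuous in $\phi$, and continuous under translation of $\phi$ and $f$ by $G'(\A)$.
\end{Lem}

\begin{proof}
Let $L'\subset G'$ be the subgroup preserving the grading. Write $h=nmc$ by the Iwasawa decomposition, with $m\in(L'\cap H_k)(\A)$ and with $n\in N'(\A)$ and $c$ in compact sets. Use the mixed model attached to $I$. Up to a character of $m$, the number $\ell(\omega(h)\phi)$ is obtained by taking the value of $\omega(c)\phi$ at $m^{-1}w$, applying $m$ and a bounded Heisenberg operator in the fibre, and then applying the theta functional of $W_0$.

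Since $w$ is surjective, $m\mapsto m^{-1}w$ is a closed embedding of $L'$ in $W_{-1}$. Hence the finite part of $m$ is confined to a compact set, and the value at $m^{-1}w$ decreases faster than any power of $\|m\|$. All other factors grow at most polynomially. The bounds involve only continuous seminorms of $\phi$, and they are locally uniform under translation.
\end{proof}

The next computation follows the induction on weights used in \cite{GZ} and \cite{Wa}. We need it for the kernel itself, before any integration against $f$.

\begin{Prop}
\label{prop:unfold}
For every $\phi\in\omega$ and almost every $h\in G'(\A)$,
\[
\int_{[U]}\theta_\phi(u,h)\psi_X(u)^{-1}\,du=\sum_{\gamma\in N'(F)\backslash G'(F)}\ell(\omega(\gamma h)\phi).
\]
\end{Prop}

\begin{proof}
For $k\geq1$, let $I_k$ be the sum of the blocks $W_{a,b}\subset I$ with $a\geq k$ or $b\geq k-1$. Let $J_k$ be the sum of those with $a\geq k$ or $b\geq k$. Then $I_{r+1}=0$, $I_1=I$, and
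\begin{align*}
J_k&=I_{k+1}\oplus A_k, & A_k&=\Hom(V_{-k},V'_{[1-k,k-1]}),\\
I_k&=J_k\oplus C_k, & C_k&=\Hom(V_{[1-k,k-2]},V'_{k-1}).
\end{align*}
Let $G'_k=G(V'_{[1-k,k-1]})$, with $G'_0=1$, and let $Q_k\subset G'_k$ be the pointwise stabilizer of $V'_{k-1}$. Let $N_k\subset U$ have Lie algebra spanned by the $Z_{e,e'}$ with $e\in V_k$ and $e'\in V_{[2-k,k]}$. The elements with $e'\in V_k$ define a central subgroup $N_k^0$, and $N_k/N_k^0$ is abelian. We have $U=N_r\rtimes(N_{r-1}\rtimes\dotsb)$. We claim that, for $1\leq k\leq r$,
\begin{equation}
\label{eq:step}
\int_{[N_k]}\theta_{I_{k+1},w}(\omega(n)\phi)\psi_X(n)^{-1}\,dn
=\sum_{\gamma\in Q_k(F)\backslash G'_k(F)}\theta_{I_k,w}(\omega(\gamma)\phi).
\end{equation}

Let $w^\sharp$ be the sum of the $w_j$ with $j\notin[2-k,k]$. Inspecting the weights, we see that $N_k$ and $G'_k$ fix $w^\sharp$ and preserve $J_k$, that $N_k$ acts trivially on $J_k^\perp/J_k$, and that $w\equiv w^\sharp+w_k$ modulo $J_k^\perp$. By \eqref{eq:expand},
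\[
\theta_{I_{k+1},w}=\sum_x\theta_{J_k,w^\sharp+x},
\]
where $x$ runs over the rational points of $\Hom(V_k,V'_{[1-k,k-1]})$.

By \eqref{eq:unip} and \eqref{eq:moment}, an element $\exp Z\in N_k^0(\A)$ acts on the term indexed by $x$ through $\psi(\kappa(x^*x,Z))$. Integration therefore kills this term unless $x$ and $w_k$ pull back the same form to $V_k$. For $k=1$ this form is non-degenerate, so $x$ is injective. Let $k\geq2$, and suppose that $xe=0$ with $0\neq e\in V_k$. The elements $\exp Z_{e,e'}$ with $e'\in V_{2-k}$ fix $w^\sharp+x$, and $\psi_X$ is non-trivial on them. Together with $N_k^0$ they generate a normal subgroup of $N_k$, so the term is again killed.

By Witt's theorem, the remaining $x$ are the $\gamma^{-1}w_k$ with $\gamma\in Q_k(F)\backslash G'_k(F)$. The corresponding terms are $\theta_{J_k,w}\circ\omega(\gamma)$. For $n=\exp Z\in N_k$, the vector $z(n)=n^{-1}w-w$ lies in $A_k\oplus C_k$. Since $w_k$ is bijective onto $V'_{k-1}$, the $C_k$-component of $z(n)$ defines an isomorphism $N_k/N_k^0\to C_k$. Comparing degrees gives $-\frac12\langle z(n),w\rangle=\frac12\langle Z\cdot w,w\rangle=\kappa(X,Z)$. Thus \eqref{eq:unip} yields
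\[
\int_{[N_k]}\theta_{J_k,w}(\omega(n)\phi)\psi_X(n)^{-1}dn
=\int_{[C_k]}\theta_{J_k}(\lambda(z)\lambda(w)\phi)\,dz=\theta_{I_k,w}(\phi).
\]
This proves \eqref{eq:step}.

Apply \eqref{eq:step} for $k=r,r-1,\dotsc,1$. Each series converges uniformly on the remaining compact domain of integration. The group $Q_k$ is the semidirect product of $G'_{k-1}$ and a unipotent group, and the product of these unipotent groups is $N'$. We obtain the stated formula as an iterated sum. By Lemma \ref{lem:conv}, it converges absolutely for almost every $h$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:coeff}]
By Proposition \ref{prop:unfold} and Lemma \ref{lem:conv}, for every $\phi$ we have
\begin{equation}
\label{eq:Br}
B_r(\phi,f)=\int_{[G']}\Bigl(\int_{[U]}\theta_\phi(u,h)\psi_X(u)^{-1}du\Bigr)f(h)\,dh.
\end{equation}
For regular $\phi$ this gives $\cF_X(\theta(\phi,f))(g)=B_r(\omega(g)\phi,f)$. By \eqref{eq:ell}, the right-hand side vanishes if $\cF_{X'}(f)=0$.

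Conversely, suppose that $B_r(\phi,f)=0$ for all regular $K_\infty$-finite $\phi$. By \eqref{eq:Br}, $B_r(\phi,f)$ depends on $\phi_{v_0}$ only through its image in $(\omega_{v_0})_{U,\psi_X}$. Lemma \ref{lem:reg}(ii) and continuity then show that $B_r(\cdot,f)$ vanishes on all of $\omega$.

We next show that $B_k(\cdot,f)=0$ implies $B_{k-1}(\cdot,f)=0$. For $z\in A_k(\A)$ and $h\in H_k(\A)$ we have $hz\in I(\A)$, and so
\[
\ell(\omega(h)\lambda(z)\phi)=\psi(\langle h^{-1}w_k,z\rangle)\,\ell(\omega(h)\phi).
\]
The dual of $A_k$ is $\Hom(V_k,V'_{\geq1-k}/V'_{\geq k})$. The group $H_k$ acts on this space, and the stabilizer of $w_k$ is $H_{k-1}$. Writing $h\cdot f$ for the right translate, we get
\[
0=\int_{H_{k-1}(\A)\backslash H_k(\A)}\psi(\langle h^{-1}w_k,z\rangle)\,B_{k-1}(\omega(h)\phi,h\cdot f)\,dh
\]
for all $z$. This is the Fourier transform of the image of a finite measure under the continuous injection $h\mapsto h^{-1}w_k$. The measure is therefore zero. Its density is continuous, and taking $h=1$ gives $B_{k-1}(\phi,f)=0$.

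We arrive at $B_0(\cdot,f)=0$. By \eqref{eq:ell} this reads
\[
\int_{[N'/U']}\ell(\omega(n)\phi)\,\cF_{X'}(f)(n)\,dn=0.
\]
Replace $\phi$ by $\lambda(z)\phi$ with $z\in W_0(F)$. For $n=\exp Z'$ with $Z'\in\g'_1(\A)$, this multiplies the integrand by $\psi(-\langle Z'w,z\rangle)$. The map $Z'\mapsto Z'w$ is injective, so we obtain every character of $[N'/U']$ in this way. Hence the integrand vanishes identically. As $\ell\neq0$, we conclude that $\cF_{X'}(f)(1)=0$. Finally, $B_r(\phi,h\cdot f)=B_r(\omega(h)^{-1}\phi,f)$, so the argument applies to every translate of $f$. Thus $\cF_{X'}(f)=0$.
\end{proof}

\section{The representations \texorpdfstring{$\Pi_\cO$}{Pi(O)}}
\label{sec:lifts}

Let $\cO$ have good parity. If $X=0$, we let $\Pi_\cO$ be the space of constant functions; note that the zero orbit of a non-zero space never has good parity in the metaplectic case. If $X\neq0$, we let $\Pi_\cO$ be the span of the forms $\theta(\phi,f)$, with $f\in\Pi_{\cO'}$ and $\phi$ regular and $K_\infty$-finite. For symplectic $V$ we have $d(V')\equiv c_1\pmod 2$, so these forms are genuine exactly in the metaplectic case.

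Let $v\neq v_0$ be finite. Varying $\phi_v$, and varying $f$ inside $\langle f\rangle_v$, we obtain the following:
\begin{equation}
\label{eq:subq}
\parbox{0.8\textwidth}{if $f\in\Pi_\cO$, then $\langle f\rangle_v$ is a subquotient of a finite sum of modules $\Theta(\langle f'\rangle_v)$, where $f'$ runs over a finite subset of $\Pi_{\cO'}$ which does not depend on $v$.}
\end{equation}
The next statement contains Theorem \ref{thm:A}(i).

\begin{Prop}
\label{prop:Pi}
The representation $\Pi_\cO$ is bounded by $\cO$ at every simple place $v\neq v_0$. Moreover, $\cO\in\WF(\Pi_\cO)$, and no other rational orbit with the same partition lies in $\WF(\Pi_\cO)$.
\end{Prop}

\begin{proof}
This is clear for $X=0$, so assume that $X\neq0$ and that the proposition holds for $\cO'$. Theorem \ref{thm:coeff} gives $\cO\in\WF(\Pi_\cO)$.

Suppose that $X_1$ occurs in $\Pi_\cO$ at $v$. By \eqref{eq:subq} and Theorem \ref{thm:GZ}, we have $X_1=y^*y$ with $yy^*\leq X'$. For $k\geq0$ this gives
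\[
\rk X_1^{k+1}=\rk\bigl(y^*(yy^*)^ky\bigr)\leq\rk X'^k=\rk X^{k+1}.
\]
So $\Pi_\cO$ is bounded by $\cO$.

Now let $X_1\in\g(F)$ have the same partition as $X$, with $\cF_{X_1}\neq0$ on $\Pi_\cO$. By Lemma \ref{lem:embed}, $V/\ker X_1$ embeds isometrically in $V'$ over $F$. The sizes agree, so we may identify the two spaces. Theorem \ref{thm:coeff}, applied to $X_1$, shows that the descent $X_1'$ lies in the wave-front set of $\Pi_{\cO'}$. By induction, $X_1'\in\cO'$. Thus $X_1$ and $X$ have isometric spaces $M_k$ for $k\geq2$. The same holds for $k=1$ by Witt cancellation, and so $X_1\in\cO$.
\end{proof}

\section{Square integrability}
\label{sec:L2}

Throughout this section $\cO$ is reduced. Put
\[
b=b(V,V')=c_1+\eta(V),\qquad b'=b(V',V'')=c_2-\eta(V).
\]
Then $b-b'=d(M_1)+2\eta(V)$. If $V'\neq0$ and $V$ is of orthogonal type, $d(M_1)$ is even and non-zero. In unitary type it is non-zero. Checking the three types, we find that for $V'\neq0$
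\begin{equation}
\label{eq:bb}
b\geq2\quad\text{and}\quad b\geq b',
\end{equation}
and that $b=b'$ only if $M_1$ is of orthogonal type and size $2$.

Call an index $i$ \emph{binary} if $M_i$ is of orthogonal type and size $2$. The identity component $T_i$ of $G(M_i)$ is then a one-dimensional torus. It does not split over $F$. For $D=F$ this is part of the definition of a reduced orbit; for quaternionic $D$, it is the norm-one torus of a quadratic subfield. Distinct binary indices have distinct $c_i$, because $c_i=c_{i+1}+2$.

\subsection{Local exponents}
Let $v$ be an odd simple place at which $D$, $V$ and all the descents of $V$ are unramified. We call a principal representation $\pi$ of $G(F_v)$ \emph{$\cO$-negative} if it has the following two properties.
\begin{enumerate}[(a)]
\item Every exponent of $\pi$ has absolute value at most $\frac{b-1}2$. If $V$ is of symplectic type, equality holds only for the characters $\xi_{V'}|\cdot|^{\pm(b-1)/2}$.
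\item If $k\geq1$ and $\tau\otimes\rho$ is an irreducible subquotient of $R_k(\pi)$, then the sum of $E(\tau)$ is at most $0$. If it is $0$, then $\max E(\tau)=\frac{c_i-2}2$ for a binary index $i$ such that $T_i$ splits at $v$.
\end{enumerate}

\begin{Prop}
\label{prop:neg}
If $\sigma$ is $\cO'$-negative, then every principal subquotient $\pi$ of $\Theta(\sigma)$ is $\cO$-negative. This includes the case $V'=0$, in which $\sigma$ and $\pi$ are trivial.
\end{Prop}

\begin{proof}
We have $b\geq b_0$, by \eqref{eq:bb} if $V'\neq0$ and trivially otherwise. Property (a) now follows from Theorem \ref{thm:Kudla}(i) and property (a) for $\sigma$. Here we use that $b'\leq b$ when $V'\neq0$, with strict inequality in symplectic type.

For (b), take $j$, $a$ and $\tau'\otimes\rho'$ as in Theorem \ref{thm:Kudla}(iii). Then
\begin{equation}
\label{eq:sum}
\sum E(\tau)=\frac{j(j-b)}2+\sum E(\tau'),
\end{equation}
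and the last sum is at most $0$. We claim that if $j\geq\max(b,1)$, then $j=b$, the index $1$ is binary, and $T_1$ splits at $v$.

If $V'=0$, then $1\leq j=k\leq d(V)/2$ and $j\geq b=d(V)+\eta(V)$. This forces $V_v$ to be a split binary quadratic space and $j=b=1$, as claimed.

Let $V'\neq0$. By \eqref{eq:bb}, $b-2j\leq-2<b_0$. We apply Theorem \ref{thm:Kudla}(ii) to $\rho$ and $\rho'$. It shows that the cuspidal support of $\rho'$, and hence that of $\sigma$, contains $\xi_V^{-1}|\cdot|^{-(2j-b-1)/2}$. Property (a) for $\sigma$ gives $2j-b\leq b'\leq b$. Thus $j=b=b'$, and the index $1$ is binary. Now $V'$ is of symplectic type and the bound in (a) is attained, so $\xi_V^{-1}=\xi_{V''}$. By \eqref{eq:witt}, the discriminant character $\xi_{M_1}=\xi_V\xi_{V''}$ is trivial at $v$. Hence $T_1$ splits at $v$, which proves the claim.

It follows that both terms in \eqref{eq:sum} are at most $0$. Suppose that both vanish. If $j=0$, then $E(\tau)=E(\tau')$, and we use (b) for $\sigma$ with the indices shifted by one. If $j=b\geq1$, then $E(\tau)$ contains $\frac{b-1}2=\frac{c_1-2}2$. This is its largest element by (a), and the claim allows us to take $i=1$.
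\end{proof}

\subsection{Global exponents}

\begin{proof}[Proof of Theorem \ref{thm:A}(ii)]
Let $f\in\Pi_\cO$. At almost every place $f$ is spherical, so the irreducible subquotients of $\langle f\rangle_v$ are principal. By \eqref{eq:subq}, Proposition \ref{prop:neg} and induction, they are $\cO$-negative for almost all simple $v$.

Suppose that $f$ is not square integrable. After translating by a maximal compact subgroup, we may assume that its restriction to the identity component of $G$ is not square integrable. That component has anisotropic centre, since $V$ is not a split binary quadratic space. We apply Langlands' criterion \cite[I.4.11]{MW95}. It provides a parabolic subgroup with Levi factor $\GL_{d_1}(D)\times\dotsb\times\GL_{d_t}(D)\times G_0$, a cuspidal representation $\tau_1\otimes\dotsb\otimes\tau_t\otimes\tau_0$ occurring in the normalized constant term of $f$, and an index $u\geq1$ such that the sum of all the exponents of $\tau_1,\dotsc,\tau_u$ is non-negative. For split even orthogonal groups we may first have to translate $f$ by a rational reflection.

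The constant term factors through the Jacquet module at each finite place. Hence, for almost all simple $v$, the multiset
\[
E_v=E(\tau_{1,v})\cup\dotsb\cup E(\tau_{u,v})
\]
is one of the multisets $E(\tau)$ in property (b). Its sum is therefore $0$, and $\max E_v=(c_{i(v)}-2)/2$ for a binary index $i(v)$ such that $T_{i(v)}$ splits at $v$. In unitary type there are no binary indices, and we have a contradiction.

In the other cases every finite place is simple. For almost all $v$, the number $\max E_v$ lies in a fixed interval $[s,s+\frac12)$. For $D=F$ this follows from the bound of Jacquet and Shalika \cite[Corollary 2.5]{JS}: the unramified exponents of a unitary cuspidal representation of $\GL_d$ have absolute value less than $\frac12$, and their sum is $0$. For quaternionic $D$, each $\tau_j$ agrees almost everywhere with a twist of a discrete representation of $\GL_{2d_j}(\A)$ \cite{BR}. By \cite{MW89}, the exponents of the latter are fixed shifts of those of a cuspidal representation, and the same bound applies.

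Such an interval contains at most one of the numbers $(c_i-2)/2$ with $i$ binary. So $i(v)=i$ is independent of $v$, and $T_i$ splits at almost all places. It then splits over $F$, a contradiction.

Thus $\Pi_\cO$ is square integrable, and it is a direct sum of irreducible representations. On one of the summands $\cF_X$ is non-zero. By Proposition \ref{prop:Pi}, the only leading orbit of that summand is $\cO$.
\end{proof}

\section{Eisenstein series}
\label{sec:Eis}

We now pass from reduced orbits to all special orbits.

\subsection{Removing two columns}
Let $i$ be an index with $c_i>0$ such that $M_i$ is zero or a split binary quadratic space. Write $M_i=L\oplus L^*$ with $L$ and $L^*$ isotropic, and put $\delta=d(L)\in\{0,1\}$. Let $Y$ be the space of lowest weight vectors in
\[
(L\otimes S_i)\oplus\bigoplus_{k>i}M_k\otimes S_k.
\]
It is isotropic, of size $c=c_{i+1}+\delta=c_i-\delta$, and we have $XY=0$ and $XV\subset Y^\perp$. Let $P$ be its stabilizer. Put $V^\flat=Y^\perp/Y$, and let $X^\flat\in\cO^\flat$ be the element induced by $X$.

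In passing to $X^\flat$, the Jordan blocks of length greater than $i$ are shortened by two, and those of length $i$ by one. So the columns of $\cO^\flat$ are those of $\cO$ with $c_i$ and $c_{i+1}$ removed.

Let $\chi_s$ be the character $|\det|^s$ of $\GL(Y)$, multiplied by Weil's genuine character in the metaplectic case. We write $\chi_s\rtimes\sigma$ for normalized induction from $P$.

\begin{Lem}
\label{lem:upper}
Let $v$ be a simple place. If $\sigma$ has finite length and is bounded by $\cO^\flat$, then $\chi_s\rtimes\sigma$ is bounded by $\cO$.
\end{Lem}

\begin{proof}
By Theorem \ref{thm:known}(iii) and the semicontinuity of rank, it is enough to consider $X_1$ with $X_1Y=0$, $X_1V\subset Y^\perp$ and $X_1^\flat\leq X^\flat$. Put $r_k=\rk X^k$ and $r_k^\flat=\rk (X^\flat)^k$. Using the flag $Y\subset Y^\perp\subset V$, we obtain
\[
\rk X_1^k\leq
\begin{cases}
r^\flat_k+2c=r_k,&k<i,\\
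r^\flat_{k-1}+c=r_k+\delta,&k=i,\\
r^\flat_{k-2}=r_k,&k>i.
\end{cases}
\]
If $\delta=1$, then $M_i$ is quadratic, so the forms $(u,X_1^iv)$ and $(u,X^iv)$ are alternating. Both $\rk X_1^i$ and $r_i$ are then even, and $\rk X_1^i\leq r_i$.
\end{proof}

\begin{Lem}
\label{lem:lower}
Let $\sigma$ be an automorphic representation of $G(V^\flat)(\A)$ with $\cO^\flat\in\WF(\sigma)$. Suppose that the Eisenstein series attached to $\chi_s\rtimes\sigma$ converge absolutely and locally uniformly. Then $\cF_X$ is non-zero on the space which they span.
\end{Lem}

\begin{proof}
Let $S=H+H_L$, where $H_L$ acts by $-1$ on $L\otimes S_i$, by $1$ on $L^*\otimes S_i$, and by $0$ on the other summands. Then $S\in\mathrm{Lie}\,P$ and $[S,X]=-2X$. The weights of $S$ on each Jordan block of $X^\flat$ are symmetric about $0$, so $S$ induces the semisimple element of a triple for $X^\flat$.

Put $N=N_S$. The centralizer of $X^\flat$ has no elements of weight $1$. Hence the image of $N\cap P$ in $G(V^\flat)$ is exactly the group $U^\flat$ attached to $X^\flat$. Since $XY=0$, the character $\psi_X$ of $N\cap P$ is the pullback of $\psi_{X^\flat}$.

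By Theorem \ref{thm:known}(ii), it suffices to show that the $(N,\psi_X)$-coefficient is non-zero. Suppose that it vanishes. View a section $f$ as a scalar function on $G(\A)$, and define a finite measure $\nu$ on the compact space $P(\A)\backslash G(\A)$ by
\[
\nu(\beta)=\int_{[N]}\sum_{\gamma\in P(F)\backslash G(F)}\beta(\gamma n)f(\gamma n)\psi_X(n)^{-1}\,dn.
\]
If $\beta$ is finite under a maximal compact subgroup, then $\beta f$ is again a section, so $\nu(\beta)=0$. Such $\beta$ are dense among the continuous functions. Therefore $\nu=0$.

Restrict $\nu$ to the Borel set $P(\A)\backslash P(\A)N(\A)$. Since $N\cap P$ is unipotent, the rational points of this set form one $N(F)$-orbit. The restriction is thus the measure on $(N\cap P)(\A)\backslash N(\A)$ with the continuous density
\[
n\mapsto\int_{[N\cap P]}f(pn)\psi_X(pn)^{-1}\,dp.
\]
So the density vanishes. Its value at $1$ is $\cF_{X^\flat}(f^\flat)(1)$, where $f^\flat\in\sigma$ is the restriction of $f$ to $G(V^\flat)(\A)$. Every element of $\sigma$ is such a restriction. This contradicts $\cO^\flat\in\WF(\sigma)$.
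\end{proof}

\subsection{The classification}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Clearly (iii) implies (ii), and (ii) implies (i) by Theorem \ref{thm:known}(i). Let $\cO$ be special. First remove pairs of equal non-zero columns for as long as possible; this is the case $\delta=0$ above. The remaining columns are distinct, and they are good because $\cO$ is special. Next remove $c_i$ and $c_{i+1}$ whenever $M_i$ is a split binary quadratic space. The columns stay distinct and good. After $t$ steps in all we reach a reduced orbit $\cO_*$, in a space $V_*$ which may be zero.

By Theorem \ref{thm:A}(ii) and Proposition \ref{prop:Pi}, there is an irreducible square-integrable $\sigma$ with $\cO_*\in\WF(\sigma)$, bounded by $\cO_*$ at all simple $v\neq v_0$. If $t=0$ we are done. Otherwise consider the Eisenstein series $E(f,s)$, $s\in\mathbb C^t$, attached to
\[
I(s)=\chi_{s_1}\times\dotsb\times\chi_{s_t}\rtimes\sigma.
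\]
In the cone of absolute convergence they may be summed in stages. Applying Lemma \ref{lem:lower} $t$ times, we find a flat section $f$ and an element $g$ such that $\cF_X(E(f,s))(g)$ is not identically zero. This function of $s$ is meromorphic \cite[IV.1]{MW95}. It is therefore non-zero at some purely imaginary $s$ at which all the Eisenstein series are regular.

For this $s$, the representation $I(s)$ is admissible and unitarizable. Its image in the space of automorphic forms is a direct sum of irreducible unitarizable representations, and $\cF_X$ is non-zero on some summand $\pi$. By Lemma \ref{lem:upper}, $\pi$ is bounded by $\cO$ at every simple place $v\neq v_0$. This proves (iii).
\end{proof}

\section{Unitary representations of \texorpdfstring{$p$}{p}-adic groups}
\label{sec:local}

The bound obtained above is local, and the auxiliary place $v_0$ may be chosen freely. This gives a converse to M{\oe}glin's theorem, for rational orbits and within the unitary dual.

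\begin{Cor}
Let $G$ be a symplectic, metaplectic, orthogonal, unitary or quaternionic unitary group over a finite extension $k$ of $\mathbb Q_p$. A nilpotent $G(k)$-orbit $\cO$ is special if and only if there is an irreducible unitarizable representation of $G(k)$ in which $\cO$ occurs and which is bounded by $\cO$.
\end{Cor}

\begin{proof}
The existence of such a representation implies that $\cO$ is special, by Theorem \ref{thm:known}(i). Conversely, let $\cO$ be special. Changing the additive character rescales the orbits, so we may use any character. Choose $F$, $D$ and a simple place $v$ which give $k$ and the local division algebra. Choose spaces over $D$ whose completions at $v$ are the spaces $M_j$ of $\cO$. They define a space $V=\bigoplus M_j\otimes S_j$ and a special rational orbit whose localization is $\cO$.

Take $v_0\neq v$, and let $\pi$ be the representation constructed in the proof of Theorem \ref{thm:B}. Its component $\pi_v$ is irreducible, unitarizable and bounded by $\cO$. The non-zero global Fourier coefficient shows that $\cO$ occurs in $\pi_v$.
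\end{proof}

\end{document}
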